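\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newcommand{\bR}{{\bf R}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\grad}{\mathrm{grad}\,}
\newcommand{\rg}{\mathrm{g}}
\newcommand{\hg}{\widehat{\mathrm{g}}}
\newcommand{\hnabla}{\widehat{\nabla}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\frac{1}{2}}
\newcommand{\medbox}[1]{\fbox{\rule[-15pt]{0pt}{35pt}$\;\;\displaystyle{#1}\;\;$}}

\begin{document}

\title{On closed simply connected Ricci-flat Lorentz manifolds:\\ a Kaluza-Klein construction}
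\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Einstein's vacuum equations are shown to have closed, simply connected Lorentzian solutions in all sufficiently large dimensions. These are geodesically complete and have generic holonomy. They are warped products of Riemannian Ricci-flat manifolds over the group $\SU(3)$, on which an exact solution of the Einstein equations with finitely many massless scalar fields is worked out. More generally, closed, simply connected, complete Ricci-flat manifolds with holonomy $\SO_0(p,q)$ are obtained for all $p,q\geq1$ with $p+q$ large enough.
\end{abstract}

\tableofcontents

\section{Introduction}

The vacuum Einstein equations for a pseudo-Riemannian metric $\hg$ on a manifold $M$ are
\begin{equation}
\Ric(\hg)=0.
\label{Vacuum}
\end{equation}
We are concerned with their solutions on manifolds that are \textit{closed}, i.e., compact without boundary, and \textit{simply connected}. In Riemannian signature, such solutions were produced by Yau \cite{Yau} and later by Joyce \cite{Joy}. All of them have special holonomy, and it is a classical problem to decide whether the generic holonomy group, $\SO(n)$, can occur; see, e.g., \cite{Bes}.

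In Lorentz signature, for which Equation (\ref{Vacuum}) was devised, even the existence of a closed simply connected solution has, to our knowledge, remained open, whatever the dimension and the holonomy.

Indeed, the usual sources of examples are of no avail. A nonzero parallel vector field, such as the null vector of a pp-wave, gives a closed $1$-form without zeros, which forces $b_1(M)>0$. In fact, Leistner and Schliebner \cite{LS} have shown that compact Ricci-flat pp-waves are plane waves covered by $\bR^n$. Stationary metrics are ruled out as well, since a timelike Killing field of a closed Ricci-flat Lorentz manifold is parallel, by a theorem of Romero and S\'anchez \cite{RS}. As for homogeneous spaces, Gibbons, L\"u and Pope \cite{GLP} found a left-invariant Einstein metric of signature $(2,6)$ on $\SU(3)$, and Coquereaux \cite{Coq} a Lorentzian one, but both have a nonzero Einstein constant. It has recently been proved that compact homogeneous Ricci-flat Lorentz manifolds are flat up to dimension six \cite{Hom}.

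We will instead look for a homogeneous spacetime filled with \textit{matter}, and then trade that matter for extra dimensions. It is well known in multidimensional gravity \cite{IM,RZ} that the sizes of Ricci-flat internal spaces behave as free massless scalar fields. Our task is therefore to solve the coupled system
\begin{equation}
\medbox{
\Delta(\rg)\phi_I=0
\qquad\&\qquad
\Ric(\rg)=\sum_{I=1}^Dd\phi_I\otimes d\phi_I
}
\label{ES}
\end{equation}
for a Lorentz metric $\rg$, with Laplace-Beltrami operator $\Delta(\rg)$, and finitely many real functions $\phi_1,\ldots,\phi_D$ on a closed simply connected manifold. The difficulty is that the wave equation of a closed spacetime has non-constant solutions only in the presence of an exact resonance, and that the resonant waves must in turn generate the very metric in which they propagate. On $\SU(3)$, this will be reduced to a quadratic Diophantine equation and a few inequalities.

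Let us agree that a metric of signature $(p,q)$ has $p$ negative and $q$ positive squares, and denote by $K$ a K3 surface. We prove the following three statements.
\begin{enumerate}
\item[(i)] \textit{The system (\ref{ES}) has a solution on $\SU(3)$ for which $\rg$ is a left-invariant Lorentz metric, $\Ric(\rg)$ is a positive definite form, and $D<1.7\cdot10^{25}$.}
\item[(ii)] \textit{For every $r\geq2\cdot10^{25}$, the closed simply connected manifold $\SU(3)\times K^r$ carries a geodesically complete Ricci-flat Lorentz metric with holonomy group $\SO_0(1,4r+7)$.}
\item[(iii)] \textit{For all $p,q\geq1$ with $p+q\geq4\cdot10^{26}$, there is a closed, simply connected, geodesically complete Ricci-flat manifold of signature $(p,q)$ with holonomy group $\SO_0(p,q)$. In the Lorentzian case $p=1$, it is enough that $p+q\geq10^{26}$.}
\end{enumerate}
In large dimensions, the problem of generic holonomy thus has a positive answer in every indefinite signature. The thresholds are enormous, and no claim is made as to their optimality. The Riemannian problem is not touched upon, since harmonic functions on a closed Riemannian manifold are constant.

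\medskip

Here is the plan of the paper.

Section \ref{WarpedSection} collects the formul\ae\ on warped products that we need, and explains how a solution of (\ref{ES}) lifts to a solution of (\ref{Vacuum}).

In Section \ref{WavesSection}, we introduce a family of left-invariant Lorentz metrics on $\SU(3)$, together with multiplets of waves whose contribution to (\ref{ES}) is left-invariant. Their dispersion relation is Equation (\ref{Dispersion}).

Section \ref{SolutionSection} singles out one metric and three multiplets, and establishes (i).

The completeness and the holonomy of the lifted metrics are dealt with in Section \ref{GlobalSection}, where (ii) and (iii) are proved.

Section \ref{ConclusionSection} lists some questions left open. The computation of the Ricci tensor and the count of the scalar fields are deferred to the Appendix.

\section{Multiply warped products: a digest}\label{WarpedSection}

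\subsection{Connection and curvature}

All manifolds are smooth and connected. Let $(N,\rg)$ and $(Y_\alpha,h_\alpha)$, for $\alpha=1,\ldots,r$, be pseudo-Riemannian manifolds, with $d_\alpha=\dim Y_\alpha\geq1$. Given $u_1,\ldots,u_r\in C^\infty(N,\bR)$, we put
\begin{equation}
M=N\times Y_1\times\cdots\times Y_r
\qquad\&\qquad
\hg=\rg+\sum_{\alpha=1}^re^{2u_\alpha}h_\alpha.
\label{Warped}
\end{equation}
The formul\ae\ of this section are standard; see \cite[Chap.~7]{ONe} for $r=1$, and \cite{IM} for the Ricci tensor in general. Below, $X,X'$ are vector fields of $N$, while $V,V'$ are vector fields of $Y_\alpha$, and $W$ is a vector field of $Y_\beta$ with $\beta\neq\alpha$.

\bigskip
$\bullet$ By the Koszul formula, the Levi-Civita connection of $\hg$ is given in terms of those, $\nabla$ and $\nabla^\alpha$, of $\rg$ and $h_\alpha$ by
\begin{equation}
\begin{aligned}
\hnabla_XX'&=\nabla_XX',
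&\qquad
\hnabla_XV&=\hnabla_VX=du_\alpha(X)\,V,\\
\hnabla_VW&=0,
&
\hnabla_VV'&=\nabla^\alpha_VV'-\hg(V,V')\,\grad u_\alpha.
\end{aligned}
\label{Connection}
\end{equation}

\bigskip
$\bullet$ Our conventions are $\hR(P,Q)=[\hnabla_P,\hnabla_Q]-\hnabla_{[P,Q]}$ and $(P\wedge Q)Z=\hg(Q,Z)P-\hg(P,Z)Q$. Define the endomorphism $L_\alpha$ of $TN$ by
\begin{equation}
\rg(L_\alpha X,X')=(\nabla du_\alpha+du_\alpha\otimes du_\alpha)(X,X').
\label{L}
\end{equation}
Differentiating (\ref{Connection}) once more, we obtain the mixed curvature operators
\begin{equation}
\hR(X,V)=V\wedge L_\alpha X
\qquad\&\qquad
\hR(V,W)=-\rg^{-1}(du_\alpha,du_\beta)\,V\wedge W.
\label{Mixed}
\end{equation}
The remaining ones are $\hR(X,X')=R^N(X,X')$ and $\hR(V,V')=R^\alpha(V,V')-\rg^{-1}(du_\alpha,du_\alpha)\,V\wedge V'$, where the curvature operators $R^N$ of $\rg$ and $R^\alpha$ of $h_\alpha$ act by zero on the other factors.

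\bigskip
$\bullet$ Put $U=\sum_\alpha d_\alpha u_\alpha$. Taking traces, we see that distinct factors of $M$ are orthogonal for the Ricci tensor, and that
\begin{eqnarray}
\label{RicBase}
\Ric(\hg)\vert_{TN}&=&\Ric(\rg)-\nabla dU-\sum_\alpha d_\alpha\,du_\alpha\otimes du_\alpha,\\
\label{RicFibre}
\Ric(\hg)\vert_{TY_\alpha}&=&\Ric(h_\alpha)-\left[\Delta(\rg)u_\alpha+\rg^{-1}(dU,du_\alpha)\right]e^{2u_\alpha}h_\alpha.
\end{eqnarray}

\subsection{Lifting massless scalar fields to the vacuum}\label{LiftSection}

Suppose that $(N,\rg,\phi_1,\ldots,\phi_D)$ solves (\ref{ES}), that every $h_\alpha$ is Ricci-flat, and that $r\geq D+1$.

Let $F$ be the hyperplane of Euclidean space $\bR^r$ orthogonal to $\delta=(\sqrt{d_1},\ldots,\sqrt{d_r})$. We fix a linear isometric embedding $\bR^D\subset F$, so that $\phi=(\phi_1,\ldots,\phi_D)$ becomes a mapping $N\to F$. For any rotation $O\in\SO(F)$, we define the warping functions through the components of $O\phi$ in the canonical basis of $\bR^r$, namely
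\begin{equation}
\medbox{
u_\alpha=\frac{(O\phi)_\alpha}{\sqrt{d_\alpha}}\,.
}
\label{u}
\end{equation}
We claim that \textit{the metric (\ref{Warped}) is then Ricci-flat}. Indeed, we have $U=\la\delta,O\phi\ra=0$, and $\Delta(\rg)u_\alpha=0$ by linearity, so that (\ref{RicFibre}) vanishes. Since $O$ is an isometry, we also have
\begin{equation}
\sum_\alpha d_\alpha\,du_\alpha\otimes du_\alpha=\sum_Id\phi_I\otimes d\phi_I=\Ric(\rg),
\label{SumSquares}
\end{equation}
so that (\ref{RicBase}) vanishes too.

For later use, we note that (\ref{L}), (\ref{SumSquares}) and $U=0$ give
\begin{equation}
\sum_\alpha d_\alpha\,\rg(L_\alpha X,X')=\Ric(\rg)(X,X').
\label{SumL}
\end{equation}

\section{Waves on the group $\SU(3)$}\label{WavesSection}

\subsection{A family of left-invariant Lorentz metrics}\label{MetricSection}

Left-invariant tensors on $\SU(3)$ will be identified with tensors on the Lie algebra $\su(3)$. In terms of the elementary matrices $E_{jk}$, a basis of the latter consists of
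\begin{equation}
\begin{gathered}
A_{jk}=E_{jk}-E_{kj},\qquad B_{jk}=i(E_{jk}+E_{kj})\qquad(1\leq j<k\leq3),\\
S=\frac{i}{2}\,\diag(1,-1,0),\qquad T=\frac{i}{2}\,\diag(1,1,-2).
\end{gathered}
\label{Basis}
\end{equation}
Call $\ft$ the span of $S$ and $T$, and $\Pi_{jk}$ the span of $A_{jk}$ and $B_{jk}$. The diagonal torus of $\SU(3)$ acts by conjugation, trivially on $\ft$ and by rotations on the three planes $\Pi_{jk}$, which are non-trivial and pairwise inequivalent irreducible modules. For any torus-invariant symmetric bilinear form, these four subspaces are therefore mutually orthogonal, and the vectors $A_{jk}$ and $B_{jk}$ are orthogonal and have the same square.

We denote by $[\,y_1,y_2,y_3,y_4\,]$ the symmetric bilinear form for which the basis (\ref{Basis}) is orthogonal, and whose quadratic form takes the value $y_1$ on $A_{13},B_{13},A_{23},B_{23}$, the value $y_2$ on $A_{12},B_{12}$, the value $y_3$ on $S$, and the value $y_4$ on $T$.

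Consider now the Lorentz metrics
\begin{equation}
\rg=[\,1,x,s,-t\,]\qquad(x,s,t>0).
\label{Metric}
\end{equation}
The trace with respect to $\rg$ reads
\begin{equation}
\Tr_\rg[\,y_1,y_2,y_3,y_4\,]=4y_1+\frac{2y_2}{x}+\frac{y_3}{s}-\frac{y_4}{t}\,.
\label{Trace}
\end{equation}
It is shown in Appendix \ref{RicciAppendix} that
\begin{equation}
\medbox{
\Ric(\rg)=\left[\,6-x+2(t-s),\;\;4+x^2-\frac{8s}{x},\;\;4s^2+\frac{8s^2}{x^2},\;\;4t^2\,\right].
}
\label{Ricci}
\end{equation}

Left-invariant vector fields on a compact group are divergence-free, since their flows preserve the Haar measure. Viewing the elements of (\ref{Basis}) as such vector fields, we thus have
\begin{equation}
\Delta(\rg)=A_{13}^2+B_{13}^2+A_{23}^2+B_{23}^2+\frac{A_{12}^2+B_{12}^2}{x}+\frac{S^2}{s}-\frac{T^2}{t}\,.
\label{Laplacian}
\end{equation}

\subsection{Multiplets of eigenfunctions}

A non-constant function is never left-invariant, but the sum of the $d\phi\otimes d\phi$ over a full multiplet is. This device is familiar from the theory of minimal immersions of homogeneous spaces \cite{Tak,DW}, and from that of boson stars with angular momentum \cite{ABB}. Let us set it up explicitly.

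Endow the complex polynomials in the six variables $z_1,z_2,z_3,w_1,w_2,w_3$ with the Fock inner product, for which the monomials $z^Jw^{J'}/\sqrt{J!\,J'!}$ are orthonormal ($J$ and $J'$ being multi-indices). The operators
\begin{equation}
e_{jk}=z_j\frac{\partial}{\partial z_k}-w_k\frac{\partial}{\partial w_j}
\label{ejk}
\end{equation}
obey the same commutation relations as the $E_{jk}$, satisfy $e_{jk}^*=e_{kj}$, and preserve the degree. Hence $E_{jk}\mapsto e_{jk}$ integrates to a unitary representation of $\SU(3)$ on the polynomials of each degree.

Given integers $a,b,c\geq0$, define a unit vector $v$ and a vector-valued function of $\gamma\in\SU(3)$ by
\begin{equation}
v=\frac{z_1^a\,z_2^b\,w_3^c}{\sqrt{a!\,b!\,c!}}
\qquad\&\qquad
\Psi_{abc}(\gamma)=\gamma\cdot v.
\label{Psi}
\end{equation}
For $X\in\su(3)$, we have $(X\Psi_{abc})(\gamma)=\gamma\cdot(Xv)$. It will be convenient to write
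\begin{equation}
\omega=\frac{a+b}{2}+c,\qquad
\mu=\frac{a-b}{2},\qquad
\ell=2ab+a+b.
\label{QuantumNumbers}
\end{equation}

\bigskip
$\bullet$ The vector $v$ is an eigenvector of $e_{11},e_{22},e_{33}$ with eigenvalues $a,b,-c$, whence
\begin{equation}
Sv=i\mu\,v
\qquad\&\qquad
Tv=i\omega\,v.
\label{Weight}
\end{equation}

\bigskip
$\bullet$ Put $C_{jk}=e_{jk}e_{kj}+e_{kj}e_{jk}$, so that $A_{jk}^2+B_{jk}^2$ acts as $-2C_{jk}$. From (\ref{ejk}) we get $e_{13}v=e_{23}v=0$, and therefore $C_{j3}v=[e_{j3},e_{3j}]v=(e_{jj}-e_{33})v$ for $j=1,2$. On polynomials in $z_1,z_2,w_3$, the operators $e_{12}$ and $e_{21}$ reduce to $z_1\partial/\partial z_2$ and $z_2\partial/\partial z_1$, so that $e_{12}e_{21}v=a(b+1)v$ and $e_{21}e_{12}v=b(a+1)v$. To sum up,
\begin{equation}
C_{13}v=(a+c)\,v,\qquad C_{23}v=(b+c)\,v,\qquad C_{12}v=\ell\,v.
\label{C}
\end{equation}

\subsection{Dispersion relation and source term}

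$\bullet$ Since $(a+c)+(b+c)=2\omega$, Equations (\ref{Laplacian}), (\ref{Weight}) and (\ref{C}) yield
\[
\Delta(\rg)\Psi_{abc}=\left(\frac{\omega^2}{t}-\frac{\mu^2}{s}-4\omega-\frac{2\ell}{x}\right)\Psi_{abc}.
\]
Hence $\Psi_{abc}$ solves the wave equation if and only if
\begin{equation}
\medbox{
\frac{\omega^2}{t}=\frac{\mu^2}{s}+4\omega+\frac{2\ell}{x}\,.
}
\label{Dispersion}
\end{equation}
Such a triple $(a,b,c)$ will be called \textit{resonant}. This condition is symmetric in $a$ and $b$.

\bigskip
$\bullet$ Expand $\Psi_{abc}$ in an orthonormal basis of the finite-dimensional module generated by $v$, and take the real and imaginary parts, $\phi$, of all its components. The sum of the corresponding $d\phi\otimes d\phi$ is, by unitarity, the left-invariant form
\begin{equation}
(X,X')\mapsto\mathrm{Re}\,\la Xv,X'v\ra.
\label{PullBack}
\end{equation}
This form is torus-invariant, because the torus multiplies $v$ by phases. It is thus block-diagonal, as explained in Section \ref{MetricSection}. Its common value on $A_{jk}$ and $B_{jk}$ is $\half(\Vert A_{jk}v\Vert^2+\Vert B_{jk}v\Vert^2)=\la v,C_{jk}v\ra$, which equals $a+c$ on $\Pi_{13}$, $b+c$ on $\Pi_{23}$, and $\ell$ on $\Pi_{12}$. By (\ref{Weight}), its values on $(S,S)$, $(S,T)$ and $(T,T)$ are $\mu^2$, $\mu\omega$ and $\omega^2$.

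Exchanging $a$ and $b$ swaps the values on $\Pi_{13}$ and $\Pi_{23}$, and changes the sign of $\mu$. The real components of the pair
\begin{equation}
\Phi_{abc}=\frac{1}{\sqrt2}\left(\Psi_{abc},\Psi_{bac}\right)
\label{Phi}
\end{equation}
therefore contribute to the right-hand side of (\ref{ES}) the tensor
\begin{equation}
\medbox{
\Theta_{abc}=[\,\omega,\ell,\mu^2,\omega^2\,].
}
\label{Theta}
\end{equation}
Comparing (\ref{Trace}) with (\ref{Dispersion}), we find that $\Tr_\rg\Theta_{abc}=0$ for every resonant triple.

\section{An exact solution of the Einstein-scalar system}\label{SolutionSection}

\subsection{Choosing the metric}

If $\Ric(\rg)$ is to be a positive combination of resonant tensors (\ref{Theta}), it must be non-negative as a quadratic form, and yet traceless. Both requirements are met by
\begin{equation}
\medbox{
x=26,\qquad s=2054=13\cdot158,\qquad t=2067=13\cdot159,
}
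\label{xst}
\end{equation}
a choice that we keep from now on.\footnote{These values belong to the family $s=x(3x+1)$, $t=s+x/2$, along which the first two entries of (\ref{Ricci}) are $6$ and $x^2-24x-4$, and the scalar curvature vanishes. We take $x=26$ because it makes the arithmetic of Section \ref{ArithmeticSection} easy.}

Indeed, since $t-s=13$ and $s/x=79$, Equation (\ref{Ricci}) becomes
\begin{equation}
\Ric(\rg)=[\,6,48,\rho,4t^2\,]
\qquad\&\qquad
\rho=4\cdot2054^2+8\cdot79^2=16\,925\,592.
\label{RicciBis}
\end{equation}
This form is positive definite. Moreover $\rho/s=4s+316/13$, so that (\ref{Trace}) gives
\begin{equation}
\Tr_\rg\Ric(\rg)=24+\frac{48}{13}+\frac{316}{13}-4(t-s)=24+28-52=0.
\label{ScalarFlat}
\end{equation}

\subsection{An arithmetic interlude}\label{ArithmeticSection}

With the values (\ref{xst}), the dispersion relation (\ref{Dispersion}), multiplied by $13$, reads
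\begin{equation}
\frac{\omega\,(\omega-8268)}{159}=\frac{\mu^2}{158}+\ell.
\label{Diophantine}
\end{equation}
We exhibit three resonant triples, whose quantities (\ref{QuantumNumbers}) will be labelled $1,2,3$.

\bigskip
$\bullet$ For $(a,b,c)=(0,0,8268)$, we have
\begin{equation}
\omega_1=8268,\qquad\mu_1=0,\qquad\ell_1=0,
\label{Mode1}
\end{equation}
and both sides of (\ref{Diophantine}) vanish.

\bigskip
$\bullet$ For $(a,b,c)=(m_2,m_2,17m_2)$ with $m_2>0$, we have
\begin{equation}
\omega_2=18m_2,\qquad\mu_2=0,\qquad\ell_2=2m_2(m_2+1).
\label{Mode2}
\end{equation}
Equation (\ref{Diophantine}) reduces to $18(18m_2-8268)=318(m_2+1)$, i.e., to $6m_2=149\,142$. Its solution is the integer
\begin{equation}
m_2=24\,857.
\label{m2}
\end{equation}

\bigskip
$\bullet$ For $(a,b,c)=(632m_3,0,m_3)$ with $m_3>0$, we have
\begin{equation}
\omega_3=317m_3,\qquad\mu_3=316m_3,\qquad\ell_3=632m_3.
\label{Mode3}
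\end{equation}
The right-hand side of (\ref{Diophantine}) equals $632m_3(m_3+1)$, and the equation reduces to $317(317m_3-8268)=159\cdot632\,(m_3+1)$. Owing to the Pell identity $317^2-159\cdot632=1$, its solution is again an integer, viz.,
\begin{equation}
m_3=317\cdot8268+159\cdot632=2\,721\,444.
\label{m3}
\end{equation}

\subsection{Superposing the three multiplets}

Let $\Phi_1,\Phi_2,\Phi_3$ and $\Theta_1,\Theta_2,\Theta_3$ be the functions (\ref{Phi}) and the tensors (\ref{Theta}) of these three triples. Define successively
\begin{equation}
\kappa_3=\frac{\rho}{\mu_3^2}\,,\qquad
\kappa_2=\frac{48-\kappa_3\ell_3}{\ell_2}\,,\qquad
\kappa_1=\frac{6-\kappa_2\omega_2-\kappa_3\omega_3}{\omega_1}\,.
\label{kappa}
\end{equation}

\bigskip
$\bullet$ These three numbers are positive. This is clear for $\kappa_3$. As $\rho<1.7\cdot10^7$ and $\mu_3>8.5\cdot10^8$, we have
\[
0<\kappa_3\omega_3<\kappa_3\ell_3=\frac{2\rho}{\mu_3}<0.04,
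\]
whence $\kappa_2>0$. It follows that
\[
0<\kappa_2\omega_2<\frac{48\,\omega_2}{\ell_2}=\frac{432}{m_2+1}<0.02,
\]
whence $\kappa_1>0$.

\bigskip
$\bullet$ In view of (\ref{Theta}), (\ref{RicciBis}) and $\mu_1=\mu_2=\ell_1=0$, the definitions (\ref{kappa}) mean exactly that
\[
\Ric(\rg)-\kappa_1\Theta_1-\kappa_2\Theta_2-\kappa_3\Theta_3=[\,0,0,0,y\,]
\]
for some $y\in\bR$. Each term on the left is traceless, by (\ref{ScalarFlat}) and by resonance, whereas the trace of the right-hand side is $-y/t$. Hence $y=0$, that is,
\begin{equation}
\medbox{
\Ric(\rg)=\kappa_1\Theta_1+\kappa_2\Theta_2+\kappa_3\Theta_3.
}
\label{Decomposition}
\end{equation}

The real components $\phi_1,\ldots,\phi_D$ of $(\sqrt{\kappa_1}\,\Phi_1,\sqrt{\kappa_2}\,\Phi_2,\sqrt{\kappa_3}\,\Phi_3)$ thus solve the system (\ref{ES}). Their number is bounded in Appendix \ref{CountAppendix} by $D<1.7\cdot10^{25}$, which completes the proof of~(i).

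\section{Global geometry of the vacuum lifts}\label{GlobalSection}

We return to the Ricci-flat metrics $\hg$ defined by (\ref{Warped}) and (\ref{u}). In Sections \ref{CompleteSection} and \ref{HolonomySection}, we assume that
\begin{enumerate}
\item[(a)] $N$ is a compact Lie group of dimension at least $2$, the metric $\rg$ is left-invariant, the system (\ref{ES}) holds, and $\Ric(\rg)$ is positive definite;
\item[(b)] each $Y_\alpha$ is closed, and $h_\alpha$ is Ricci-flat and either positive or negative definite;
\item[(c)] $r\geq D+2$.
\end{enumerate}

\subsection{Geodesic completeness}\label{CompleteSection}

Closed manifolds with an indefinite metric need not be complete. We claim that, nonetheless, \textit{$(M,\hg)$ is geodesically complete for every $O\in\SO(F)$}. The proof adapts Marsden's argument for compact homogeneous spaces \cite{Mar}.

By (\ref{Connection}), a curve $\tau\mapsto(\gamma_0,\gamma_1,\ldots,\gamma_r)$ of $M$ is a geodesic if and only if
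\begin{equation}
\nabla_{\dot\gamma_0}\dot\gamma_0=\sum_\alpha e^{2u_\alpha}h_\alpha(\dot\gamma_\alpha,\dot\gamma_\alpha)\,\grad u_\alpha
\qquad\&\qquad
\nabla^\alpha_{\dot\gamma_\alpha}\dot\gamma_\alpha=-2\,du_\alpha(\dot\gamma_0)\,\dot\gamma_\alpha.
\label{Geodesic}
\end{equation}
The second equation shows that $c_\alpha=e^{4u_\alpha}h_\alpha(\dot\gamma_\alpha,\dot\gamma_\alpha)$ is a constant of the motion. Since $u_\alpha$ is bounded and $h_\alpha$ is definite, the velocity $\dot\gamma_\alpha$ stays in a compact subset of $TY_\alpha$.

The first equation now reads $\nabla_{\dot\gamma_0}\dot\gamma_0=Z(\gamma_0)$, where $Z=\sum_\alpha c_\alpha e^{-2u_\alpha}\grad u_\alpha$ is a fixed smooth vector field of $N$. Any right-invariant vector field $\xi$ is a Killing field of $\rg$, so that
\[
\frac{d}{d\tau}\,\rg(\dot\gamma_0,\xi)=\rg(Z,\xi)
\]
is bounded. The right-invariant vector fields provide a global frame of $N$. On any bounded interval of $\tau$, the velocity $\dot\gamma_0$ therefore stays in a compact subset of $TN$. No orbit of the geodesic flow can thus leave all compact subsets of $TM$ in finite time, which proves the claim.

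\subsection{The holonomy algebra}\label{HolonomySection}

Fix a point of $M$, lying over $o\in N$, and let $\hol$ be the holonomy algebra of $\hg$ there. If $(p,q)$ is the signature of $\hg$, we claim that
\begin{equation}
\medbox{
\hol=\so(p,q)
}
\label{hol}
\end{equation}
\textit{for all $O$ in an open dense subset of $\SO(F)$}.

\bigskip
$\bullet$ We first show that, for all $O$ in such a subset,
\begin{equation}
\rg^{-1}(du_\alpha,du_\beta)(o)\neq0\qquad\hbox{for all }\alpha\neq\beta.
\label{Generic}
\end{equation}
The differential $d\phi_o:T_oN\to F$ is injective, by (\ref{ES}) and the definiteness of $\Ric(\rg)$. The symmetric endomorphism $\Gamma=d\phi_o\circ\rg^{-1}\circ(d\phi_o)^t$ of $F$ consequently has rank $\dim N$, and
\[
2\leq\dim N\leq D<r-1=\dim F.
\]
In particular, $\dim F\geq3$, and $\Gamma$ is not a multiple of the identity. Now the symmetric endomorphisms of $F$ split, under $\SO(F)$, into the scalar ones and the irreducible module of the traceless ones. The linear span of the $O\Gamma O^{-1}$ therefore contains all traceless symmetric endomorphisms.

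Let $\varepsilon_\alpha$ be the orthogonal projection on $F$ of the $\alpha$-th canonical vector of $\bR^r$. It is nonzero, since that vector is not parallel to $\delta$. Equation (\ref{u}) gives
\begin{equation}
\sqrt{d_\alpha d_\beta}\;\rg^{-1}(du_\alpha,du_\beta)(o)=\la O\Gamma O^{-1}\varepsilon_\alpha,\varepsilon_\beta\ra.
\label{Entry}
\end{equation}
If (\ref{Entry}) vanished for all $O$, the tensor $\varepsilon_\alpha\otimes\varepsilon_\beta+\varepsilon_\beta\otimes\varepsilon_\alpha$ would be orthogonal to all traceless symmetric endomorphisms, hence be a multiple of the identity. This is impossible, as its rank is $1$ or $2$. Each of the finitely many functions (\ref{Entry}) is thus a nonzero analytic function on the connected group $\SO(F)$, and (\ref{Generic}) holds on an open dense subset.

\bigskip
$\bullet$ Assume now (\ref{Generic}). The Lie algebra $\hol$ contains all curvature operators at the chosen point \cite{AS}. We will use repeatedly the identity
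\begin{equation}
[\,P\wedge W,\,W\wedge Q\,]=\hg(W,W)\,P\wedge Q,
\label{Bracket}
\end{equation}
valid whenever $P$ and $Q$ are orthogonal to $W$.

By (\ref{Mixed}) and (\ref{Generic}), we have $V\wedge W\in\hol$ for $V\in TY_\alpha$ and $W\in TY_\beta$ with $\alpha\neq\beta$. Any such $W\neq0$ is non-null, so that (\ref{Bracket}) gives $V\wedge V'\in\hol$ for all $V,V'\in TY_\alpha$ as well.

Next, let $V\in TY_\alpha$ and $X\in T_oN$. Then $V\wedge L_\beta X\in\hol$ for every $\beta$. For $\beta=\alpha$, this is (\ref{Mixed}). For $\beta\neq\alpha$, it follows by applying (\ref{Bracket}) to $V\wedge W$ and $W\wedge L_\beta X$, with $W\in TY_\beta$ nonzero. The endomorphism $\sum_\beta d_\beta L_\beta$ of $T_oN$ is invertible, by (\ref{SumL}) and the definiteness of $\Ric(\rg)$. Hence $V\wedge X\in\hol$ for all $X\in T_oN$.

A last application of (\ref{Bracket}) gives $X\wedge X'\in\hol$ for all $X,X'\in T_oN$. All bivectors have been obtained, and (\ref{hol}) is proved.

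\subsection{The simply connected examples}

We need closed simply connected Riemannian Ricci-flat manifolds of dimensions $4$, $6$ and $7$. By Yau's theorem \cite{Yau}, every compact K\"ahler manifold with vanishing first Chern class has a Ricci-flat metric. This applies to the K3 surface $K$ and to a smooth quintic threefold $K_6$, both simply connected. Joyce \cite{Joy} has constructed a closed simply connected $7$-manifold $K_7$ with a metric of holonomy $G_2$, which is therefore Ricci-flat.

Let us also recall that the holonomy group of a simply connected manifold is connected, and that a change of sign of the metric does not alter the Levi-Civita connection.

\bigskip
$\bullet$ Take for $N$ the group $\SU(3)$ with the solution of Section \ref{SolutionSection}, and $Y_1=\cdots=Y_r=K$ with $r\geq2\cdot10^{25}$. Conditions (a), (b), (c) are satisfied. For generic $O$, the closed simply connected manifold
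\begin{equation}
\medbox{
M=\SU(3)\times K^r
\qquad\&\qquad
\hg=[\,1,\,26,\,2054,\,-2067\,]+\sum_{\alpha=1}^re^{(O\phi)_\alpha}\,h_\alpha
}
\label{Example}
\end{equation}
is thus Lorentzian, Ricci-flat and geodesically complete, and its holonomy group is $\SO_0(1,4r+7)$. This proves~(ii).\footnote{The timelike vector field $T$ is a Killing field of $\rg$, but not of $\hg$, since the warping functions oscillate along its orbits. This is how the obstruction of \cite{RS} is avoided.}

\bigskip
$\bullet$ Let now $p,q\geq1$ be as in (iii), and put $n=p+q$. Up to a change of sign of $\hg$, we may assume that $p\leq q$. Choose $k\in\{1,2,3,4\}$ with $k\equiv p$ modulo $4$, so that $k\leq p$.

Take $N=\SU(3)^k$ with the product metric, of signature $(k,7k)$. The pull-backs of the $\phi_I$ by the $k$ projections solve (\ref{ES}) on $N$. Hence (a) holds, with $kD$ scalar fields.

Since $0,6,7,13$ represent all residues modulo $4$, and $q-7k\geq13$, we can write
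\[
q-7k=4\nu_4+6\nu_6+7\nu_7
\]
with an integer $\nu_4\geq0$, and $\nu_6,\nu_7\in\{0,1\}$. We take as fibres $(p-k)/4$ copies of $K$ with a negative definite Ricci-flat metric, together with $\nu_4$, $\nu_6$ and $\nu_7$ copies of $K$, $K_6$ and $K_7$ with positive definite ones. Then (b) holds, $M$ is closed and simply connected, and $\hg$ has signature $(p,q)$.

It remains to check (c), namely $r\geq kD+2$. The number of fibres satisfies $r\geq(n-8k-13)/4\geq(n-45)/4$. If $n\geq4\cdot10^{26}$, this exceeds $9\cdot10^{25}>4D+2$. If $p=1$ and $n\geq10^{26}$, then $k=1$ and $r>2\cdot10^{25}>D+2$. Sections \ref{LiftSection}, \ref{CompleteSection} and \ref{HolonomySection} now apply, and (iii) is proved.

\section{Conclusion \& outlook}\label{ConclusionSection}

We have shown that the vacuum Einstein equations admit closed simply connected Lorentzian solutions, and that these can be chosen complete and of generic holonomy in every sufficiently large dimension. The same holds in every other indefinite signature. The construction rests on the identity (\ref{Decomposition}), which expresses the Ricci tensor of a left-invariant Lorentz metric on $\SU(3)$ through solutions of its own wave equation.

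The least dimension of a closed simply connected Ricci-flat Lorentz manifold remains unknown. It is at least $5$. Indeed, closed simply connected manifolds of dimension $2$ or $4$ have positive Euler characteristic, hence carry no Lorentz metric. In dimension $3$, the metric would be flat, and its developing map would be a local diffeomorphism from a compact manifold to $\bR^3$. Our upper bound comes almost entirely from the third multiplet (\ref{Mode3}), and other metrics or other homogeneous bases might lower it considerably.

Let us finally observe that our examples, although of generic holonomy, are built from Riemannian fibres of special holonomy. It would be interesting to know whether such fibres can be dispensed with, and in particular whether some odd-dimensional sphere carries a Ricci-flat Lorentz metric.

\appendix

\section{Appendix}

\subsection{The Ricci tensor of the left-invariant metrics}\label{RicciAppendix}

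Let $\rg$ be a left-invariant metric on a unimodular Lie group with Killing form $\mathcal{B}$. If $(X_j)$ is an orthogonal basis of the Lie algebra, and $\rg_j=\rg(X_j,X_j)$, then
\begin{equation}
\Ric(\rg)(X,X)=-\half\,\mathcal{B}(X,X)-\half\,\Sigma_1(X)+\half\,\Sigma_2(X),
\label{Besse}
\end{equation}
where
\[
\Sigma_1(X)=\sum_j\frac{\rg([X,X_j],[X,X_j])}{\rg_j}
\qquad\&\qquad
\Sigma_2(X)=\sum_{j<k}\frac{\rg([X_j,X_k],X)^2}{\rg_j\,\rg_k}\,.
\]
See \cite[7.38]{Bes} for the positive definite case. Both sides of (\ref{Besse}) are rational functions of $\rg$, so the formula holds in any signature.

For $\su(3)$, we have $\mathcal{B}(X,X)=6\,\Tr(X^2)$. Put $A_{kj}=-A_{jk}$ and $B_{kj}=B_{jk}$. For $Z=i\,\diag(\zeta_1,\zeta_2,\zeta_3)\in\ft$ and distinct indices $j,k,l$, the brackets are
\begin{equation}
\begin{gathered}
{}[Z,A_{jk}]=(\zeta_j-\zeta_k)B_{jk},\qquad[Z,B_{jk}]=-(\zeta_j-\zeta_k)A_{jk},\\
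{}[A_{12},B_{12}]=4S,\qquad[A_{13},B_{13}]=2(T+S),\qquad[A_{23},B_{23}]=2(T-S),\\
{}[A_{jk},A_{kl}]=-[B_{jk},B_{kl}]=A_{jl},\qquad[A_{jk},B_{kl}]=[B_{jk},A_{kl}]=B_{jl}.
\end{gathered}
\label{Brackets}
\end{equation}
The metric (\ref{Metric}) is torus-invariant, and so is its Ricci tensor. It is therefore enough to evaluate (\ref{Besse}) on $A_{13}$, $A_{23}$, $A_{12}$ and on $\ft$.

\bigskip
$\bullet$ For $X=A_{13}$ or $X=A_{23}$, we find $\mathcal{B}(X,X)=-12$, and
\[
\Sigma_1=4(s-t)+2x+\frac{2}{x}+\frac{1}{4s}-\frac{9}{4t}
\qquad\&\qquad
\Sigma_2=\frac{2}{x}+\frac{1}{4s}-\frac{9}{4t}\,.
\]
Hence $\Ric(\rg)(X,X)=6-x+2(t-s)$.

\bigskip
$\bullet$ For $X=A_{12}$, we find $\mathcal{B}(X,X)=-12$, and
\[
\Sigma_1=\frac{16s}{x}+4+\frac{x}{s}
\qquad\&\qquad
\Sigma_2=2x^2+\frac{x}{s}\,.
\]
Hence $\Ric(\rg)(X,X)=4+x^2-8s/x$.

\bigskip
$\bullet$ For $X=\sigma S+\tau T$, the endomorphism $\mathrm{ad}\,X$ is skew with respect to $\rg$, so that $\Sigma_1=-\mathcal{B}(X,X)$. Only the second line of (\ref{Brackets}) contributes to $\Sigma_2$, and we are left with
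\[
\Ric(\rg)(X,X)=\frac{8s^2\sigma^2}{x^2}+2(s\sigma-t\tau)^2+2(s\sigma+t\tau)^2
=\left(4s^2+\frac{8s^2}{x^2}\right)\sigma^2+4t^2\tau^2.
\]
This proves Equation (\ref{Ricci}).

\subsection{Counting the scalar fields}\label{CountAppendix}

The polynomial $z_1^{a+b}w_3^c$ is annihilated by $e_{12}$ and $e_{23}$. It is thus a highest weight vector, with Dynkin labels $(a+b,c)$. By Weyl's formula, it generates an irreducible module $\cH$ of complex dimension
\begin{equation}
\dim\cH=\half\,(a+b+1)(c+1)(a+b+c+2).
\label{Weyl}
\end{equation}
Applying powers of $e_{21}$, we see that $\cH$ contains $z_1^az_2^bw_3^c$ and $z_1^bz_2^aw_3^c$. The function (\ref{Phi}) therefore takes its values in $\cH\oplus\cH$, and has $4\dim\cH$ real components.

For the first two triples of Section \ref{ArithmeticSection}, the dimension (\ref{Weyl}) is less than $10^8$ and $10^{16}$ respectively. For the third one, since $m_3+1<2.73\cdot10^6$, it is at most
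\[
\half\cdot632\cdot633\,(m_3+1)^3<4.1\cdot10^{24}.
\]
Altogether, $D<1.7\cdot10^{25}$.

\end{document}
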